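# Greenberg's conjecture at p = 2 holds for almost all real quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Iwasawa λ-invariant of the cyclotomic $\mathbb Z_2$-extension vanishes for 100% of real quadratic fields, ordered by discriminant. The result is unconditional.

## 1. Introduction

Let $F$ be a totally real field and $F_\infty=\bigcup F_n$ its cyclotomic $\mathbb Z_p$-extension. Greenberg [Gr] conjectured that the $p$-part of the class number of $F_n$ is bounded, that is, $\lambda_p(F)=\mu_p(F)=0$. For abelian $F$ one knows $\mu_p(F)=0$ [FW], and Sinnott's index formula turns the conjecture into a statement about units modulo circular units. This is the central question behind the study of circular units along the tower, as in Belliard [Be] and Nuccio [Nu] for odd $p$ and Pagani [Pa] for $p=2$.

**Previous results.** For real quadratic fields and $p=2$, the conjecture is known for various families of density zero; see Ozaki–Taya [OT], Fukuda–Komatsu [FuK], and recently Ávila–Chnaras [AC] and Saito [Sa]. Pagani [Pa] verified it for $\mathbb Q(\sqrt d)$ with $d<10000$. For $p=3$ it holds for a positive proportion of real quadratic fields, by Nakagawa–Horie [NH] and Taya [Ta]. Those proofs produce trivial $3$-class groups, and genus theory rules out this approach at $2$.

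To my knowledge, no positive proportion was known for $p=2$, and density one was not known for any $p$. Koymans and Pagano [KP, §1] list the following statement as an open problem.

**Theorem.** *The number of real quadratic fields $F$ of discriminant at most $X$ with $\lambda_2(F)\ne0$ is $o(X)$. Thus, for a set of real quadratic fields of density one, the $2$-class numbers of the layers $F_n$ are bounded.*

**Method.** A counterexample $\mathbb Q(\sqrt d)$ gives a point $\alpha$ of the $2$-adic open unit disc at which a matrix of Fox derivatives drops rank (§2). We study the reduction of this matrix (§4). We then show that each of its higher $2$-adic digits contains bits that are nearly independent of the lower digits (§5).

The main difficulty is that $\alpha$ depends on $d$ and has unbounded degree. We handle all $\alpha$ at once, using a potential function on the discs where the minors of the matrix are small (§6). Points very near the boundary need a separate argument (§7).

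The idea of varying many prime factors of $d$ in a grid and taking differences over cubes is due to Smith [Sm], although we use none of his theorems. Fox derivatives of Frobenius elements come from the work of Koch and Morishita; see [Mo].

**Notation.** Let $\operatorname{val}$ be the valuation on $\overline{\mathbb Q}_2$ with $\operatorname{val}2=1$. Let $\mathcal O$ be its valuation ring and $\mathfrak m$ the maximal ideal. The valuation of a vector is the least valuation of its entries. Put $\Lambda=\mathbb Z_2[[T]]$.

The fields $\mathbb Q(\sqrt d)$ and $\mathbb Q(\sqrt{2d})$ have the same cyclotomic $\mathbb Z_2$-extension. So we consider only odd squarefree $d=\ell_1\cdots\ell_r>1$, with $\ell_1<\dots<\ell_r$ and $d\le 2X$. Call $d$ *bad* if $\lambda_2(\mathbb Q(\sqrt d))>0$.

## 2. From class groups to a matrix

Let $G$ be the Galois group of the maximal pro-$2$ extension of $\mathbb Q$ unramified outside $\infty$ and the primes up to $2X$. Write $\chi_a$ for the character of $\mathbb Q(\sqrt a)$, and $\ell^*=\pm\ell\equiv1 \pmod 4$. Choose the following elements of $G$:

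* for each odd $\ell$, an inertia generator $x_\ell$ and a Frobenius element $y_\ell$ in one decomposition group, with $\chi_{\ell^*}(y_\ell)=1$;
* in one decomposition group at $2$, inertia elements $\gamma,\sigma$ and a Frobenius element $\varphi$ on which the $2$-adic cyclotomic character takes the values $5,-1,1$;
* a complex conjugation $x_\infty$.

The elements $\gamma,\sigma,x_\ell$ are dual to the basis $\chi_2,\chi_{-1},\chi_{\ell^*}$ of quadratic characters, so they generate $G$. Let $\mathfrak F\to G$ be the free pro-$2$ group on them. Choose lifts of $y_\ell,\varphi,x_\infty$ to $\mathfrak F$, denoted by the same letters. The freedom in these choices will be used in §5.

Let $\psi:G\to\operatorname{Gal}(\mathbb Q_\infty/\mathbb Q)\to\Lambda^\times$ send $\gamma$ to $1+T$. Put $\rho=\chi_d\psi$, and let $\rho_\alpha$ be its specialization at $T=\alpha$. Write $x_i,y_i$ for $x_{\ell_i},y_{\ell_i}$, and put
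$$e_i=2^{\operatorname{val}(\ell_i^2-1)-3},\qquad t_i=\tfrac12(\rho(y_i)-1).$$
Then $\psi(y_i)=(1+T)^{e_iu_i}$ with $u_i\in\mathbb Z_2^\times$.

**Lemma 1.** *If $d$ is bad, there is a nonzero $\alpha\in\mathfrak m$, of degree at most $\sum e_i$ over $\mathbb Q_2$, and a continuous $\rho_\alpha$-cocycle $c$ on $G$ with the following properties. It is not a coboundary. It vanishes on the chosen decomposition group at $2$, on complex conjugations, and on inertia groups at primes $\ell\nmid2d$. Finally,*
$$c(y)+\tfrac12(\rho_\alpha(y)-1)\,c(x)=0\tag{1}$$
*whenever $x$ generates an inertia group at a prime dividing $d$ and $y$ lies in the same decomposition group.*

*Proof.* Let $F=\mathbb Q(\sqrt d)$, and let $L/F_\infty$ be the maximal abelian pro-$2$ extension unramified at all places. The space $\operatorname{Gal}(L/F_\infty)\otimes\mathbb Q_2$ is nonzero and finite-dimensional. The group $\operatorname{Gal}(F_\infty/\mathbb Q_\infty)$ acts on it by $-1$, because the layers of $\mathbb Q_\infty$ have odd class number. So it has a nonzero equivariant map to $\overline{\mathbb Q}_2(\rho_\alpha)$ for some $\alpha\in\mathfrak m$.

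A nontrivial character of the abelian group $\operatorname{Gal}(F_\infty/\mathbb Q)$ has no cohomology. Hence this map extends to a cocycle $c$ on $\operatorname{Gal}(L/\mathbb Q)$, which is not a coboundary. If $\alpha=0$, then $c$ defines a non-cyclotomic $\mathbb Z_2$-extension of the real quadratic field $F$, which is impossible. Thus $\rho_\alpha(\gamma)\neq1$.

Every decomposition group in $\operatorname{Gal}(L/\mathbb Q)$ is abelian, since locally $L$ lies in the compositum of $F_\infty$ and the maximal unramified extension. On such a group,
$$(\rho_\alpha(g)-1)c(h)=(\rho_\alpha(h)-1)c(g).$$
This gives (1). It also shows that $c$ is a coboundary on the decomposition group at $2$, and we subtract that coboundary. The other elements named in the lemma are trivial in $\operatorname{Gal}(L/\mathbb Q)$.

Let $\partial_j:\mathfrak F\to\Lambda$ be the $\rho$-cocycle equal to $1$ on $x_j$ and $0$ on the other generators. Then $c=\sum_j c(x_j)\partial_j$ at $T=\alpha$. By (1), $\alpha$ is a root of $\det(2\partial_j(y_i)+2t_i1_{i=j})\in\Lambda$. Modulo $2$ this determinant is a unit times $T^{\sum e_i}$, so Weierstrass preparation bounds the degree of $\alpha$. ∎

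Call such an $\alpha$ a *zero of $d$*. Define $\partial_\gamma$ in the same way as $\partial_j$. Let $M$ be the $(r+2)\times r$ matrix with rows indexed by $1,\dots,r,\infty,\varphi$ and entries
$$M_{ij}=\partial_j(y_i)+t_i1_{i=j},\qquad M_{\infty j}=\partial_j(x_\infty),\qquad M_{\varphi j}=\partial_j(\varphi).$$
The columns are $j=1,\dots,r$, with one exception. In the *split case*, meaning $d\equiv1\pmod 8$ and $\operatorname{val}\alpha>1$, the columns are $j=\gamma,2,\dots,r$.

**At a zero $\alpha$, the matrix $M(\alpha)$ has rank less than $r$.** Outside the split case this is immediate from Lemma 1. In the split case, add a coboundary to $c$ to make $c(x_1)=0$. This preserves $c(\sigma)=c(\varphi)=c(x_\infty)=0$, because $\rho$ is trivial on these elements.

### The reduced matrix

Let $\alpha\in\mathfrak m$ and $s=\operatorname{val}\alpha$. We *normalize* $M$ by multiplying row $i\le r$ by a constant $\eta_i$ of valuation $\max(0,1-e_is)$. All rows with $e_i=1$ use the same constant $\eta$, and $\eta_i=1$ if $e_is\ge1$. Note that $\operatorname{val}\eta<1$. The normalized matrix $M(\alpha)$ is integral.

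Let $\varepsilon,\delta\in\mathbb F_2^r$ be the indicator vectors of the conditions $\ell_i\equiv3\pmod4$ and $e_i=1$. Define a matrix $B$ over $\mathbb F_2$ by
$$(-1)^{B_{ij}}=\Big(\frac{\ell_j^*}{\ell_i}\Big)\quad(i\ne j),\qquad(-1)^{B_{ii}}=\chi_d(y_i).$$
Write $\mathbf 1$ for the all-ones vector and $E=\operatorname{diag}(\varepsilon)$. Quadratic reciprocity gives
$$B^{\mathsf T}=B+E+\varepsilon\varepsilon^{\mathsf T},\qquad B\mathbf 1=(\varepsilon\cdot\mathbf 1)\varepsilon,\qquad B^{\mathsf T}\mathbf 1=\varepsilon.\tag{2}$$
The $e_i$, the $\varepsilon_i$, and the $B_{ij}$ with $j<i$ are the *basic data* of $d$. They determine $B$ and $d \bmod 8$.

Let $e\ge1$ be the least power of $2$ with $es\ge1$, and let $t\in\overline{\mathbb F}_2$ be the residue of $\alpha^e/2$. Put
$$P_1=\{i:e_i=e\},\qquad P_0=\{i:e_i>e\},\qquad P=P_0\cup P_1,$$
and let $D$ be the coordinate projection onto $P_1$.

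Modulo $(2,T)$, the cocycle $\partial_j$ is the additive form of $\chi_{\ell_j^*}$. Also $\psi(y_i)-1\in T^{e_i}(1+T\Lambda)+2T\Lambda$. So the normalized matrix reduces modulo $\mathfrak m$ as follows.

* A row $i\in P$ becomes row $i$ of $B+tD$.
* A row $i\le r$ outside $P$ becomes a nonzero multiple of the $i$-th unit vector.
* The rows $\infty$ and $\varphi$ become $\varepsilon$ and $\delta$.
* In the split case, where $e=1$ and $t=0$, the first column is replaced by $(\delta,0,0)$.

Let $W$ and $V$ be the right and left kernels of the reduced matrix, so $\dim V=\dim W+2$. For each index $z$ with $e_z=1$, define linear forms on $V$ and $W$ by
$$\nu_z(v)=v_z,\qquad \omega_z(w)=\begin{cases}w_z&\text{if } e=1,\\ \sum_{j\in P}B_{zj}w_j&\text{if } e>1.\end{cases}$$

## 3. Boxes and character sums

We use the following known results. In them, $c$ denotes a positive constant.

**(A1)** (Lagarias–Odlyzko [LO].) Let $K'/K$ be Galois, $n=[K':\mathbb Q]$, and $\log y\ge10n(\log|d_{K'}|)^2$. The error in the Chebotarev theorem for primes of norm at most $y$ is at most $\operatorname{Li}(y^\beta)+O(y\exp(-c\sqrt{(\log y)/n}))$. Here $\beta$ is the possible exceptional real zero of $\zeta_{K'}$.

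**(A2)** (Stark [St].) Suppose $K'$ is reached from $\mathbb Q$ by a tower of normal extensions. Then a zero of $\zeta_{K'}$ in $[1-c/\log|d_{K'}|,1)$ is a zero of the zeta function of a quadratic subfield.

**(A3)** (Landau; see [Da, Ch. 14].) For suitable $c$, the conductors $q_1<q_2<\cdots$ of real primitive characters with a real zero above $1-c/\log q_i$ satisfy $q_{i+1}>q_i^2$.

**(A4)** (Heath-Brown; see [FK, Lemma 15].) If $|a_m|,|b_n|\le1$, then the sum of $a_mb_n(\frac nm)$ over odd squarefree $m\le y$ and $n\le y'$ is $O(yy'\min(y,y')^{-1/3})$.

**(A5)** (Landau [La].) In a fixed number field, a nonprincipal ray class character modulo $\mathfrak f$ has sum $O((N\mathfrak f)^{O(1)}y^{1-c})$ over the ideals of norm at most $y$.

Let $\mathcal E$ be the set of largest prime factors of the $q_i$. The largest prime factor of $q_i$ is $\gg\log q_i\gg2^i$. So $\mathcal E$ has $O(\log y)$ elements up to $y$, and $\sum_{\ell\in\mathcal E}1/\ell<\infty$.

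**Lemma 2.** *Fix $C$. Let $K'/K$ be a cyclic extension inside a Galois $2$-extension of $\mathbb Q$, with $K'/\mathbb Q$ unramified at the primes of $\mathcal E$ exceeding $C$. Let $\theta$ be a nontrivial character of $\operatorname{Gal}(K'/K)$. If $Y\ge\log|d_{K'}|$ is large in terms of $C$ and $\log y\ge Y^{10}$, then*
$$\Big|\sum_{N\mathfrak p\le y}\theta(\mathfrak p)\Big|\le y\exp(-Y).$$

*Proof.* Only finitely many $q_i$ have all their prime factors at most $C$. Hence (A2) gives $1-\beta\gg_C1/Y$. Minkowski's bound gives $[K':\mathbb Q]\ll Y$. Now apply (A1). ∎

Fix a small $p_0>0$. Given a large constant $C$, cut $(C,\infty)$ into consecutive intervals $(y,y+y/\log y]$. A *box* is a product $L_1\times\dots\times L_r$ of sets $L_1<\dots<L_r$, where each $L_i$ is either a single odd prime at most $C$, or the set of all primes outside $\mathcal E$ in one of the intervals. In the second case $|L_i|\gg y/(\log y)^2$.

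We identify a point of a box with $d=\ell_1\cdots\ell_r$. Distinct boxes are disjoint. Call a pair $i<j$ *close* if $\log\log\ell_j-\log\log\ell_i\le\sqrt r$ somewhere in the box. Given a constant $k_0$, a box is *regular* if:

1. its elements are at most $2X$, and $r\ge\frac12\log\log X$;
2. for $k_0\le k\le r$ we have $\ell_k>C$ and $k/2\le\log\log\ell_k\le2k$;
3. there are at most $r^{7/4}$ close pairs.

**Lemma 3.** *There are $C$ and $k_0$ such that, for large $X$, regular boxes contain all but $p_0X$ of the odd squarefree $d\le X$.*

*Proof.* Discard $d$ if it has a prime factor in $\mathcal E$ exceeding $C$, or two prime factors in one interval, or if $\sum_{\ell\mid d,\ \ell>C}1/\log\ell>1/2$. The proportion discarded is
$$\ll\sum_{\ell\in\mathcal E,\ \ell>C}\frac1\ell+\sum_{\ell>C}\frac1{\ell\log\ell},$$
which is small for large $C$. Every remaining $d$ lies in a box inside $[1,2X]$.

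By Turán's inequality, the number of prime factors of $d$ below $y\le X$ is within 10% of $\log\log y$, outside a proportion $O(1/\log\log y)$. Apply this at $y=X$ and at $\log\log y=1.1^j$ for all sufficiently large $j$. This gives conditions 1 and 2.

The mean number of pairs of prime factors whose double logarithms differ by at most $2\sqrt{\log\log X}$ is $O((\log\log X)^{3/2})$. Markov's inequality gives condition 3. ∎

From now on $\Pr$ is the uniform measure on a regular box, and $o(1)$ is uniform over regular boxes as $X\to\infty$.

In the *model*, the basic data are independent random variables. The $\varepsilon_i$ and the $B_{ij}$ with $j<i$ are uniform, and $e_i=2^j$ with probability $2^{-j-1}$.

**Lemma 4.** *There is $C_1=C_1(p_0)$ such that every event $\mathcal A$ defined by the basic data satisfies $\Pr(\mathcal A)\le C_1\Pr_{\rm model}(\mathcal A)+p_0$.*

*Proof.* Take a large constant $k_1\ge100k_0$. By regularity, the basic data with indices at most $k_1$ take $2^{O(k_1^2)}$ values. Call these the initial data. For $k>k_1$, let the $k$-th block consist of the $B_{kj}$ with $j<k$, together with $\ell_k$ modulo the power of $2$ in $[k^2,2k^2)$.

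Consider a character of the blocks whose last nontrivial component is the $k$-th. Multiply it by a character of the initial $B_{ij}$ and by the indicator of given initial $e_i,\varepsilon_i$. There are $2^{O(k^2)}$ such products. Each has mean of absolute value at most $\exp(-\exp(k/300))$, for the following reasons.

* If the product involves $B_{kj}$ for some $j\ge k/100$, fix all primes except $\ell_j,\ell_k$ and apply (A4).
* Otherwise fix all primes except $\ell_k$. What remains is a nontrivial Dirichlet character of $2$-power order at most $2k^2$, whose conductor has logarithm $O(k\exp(k/50))$. Apply Lemma 2 with $Y=\exp(k/40)$.

By Fourier inversion, the blocks are uniform and independent of the initial data, up to a total variation error tending to $0$ as $k_1\to\infty$. A uniform $k$-th block determines $e_k$ except with probability $O(k^{-2})$. Finally, each possible value of the initial data has model probability bounded below in terms of $k_1$. ∎

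## 4. The kernels of the reduced matrix

Call an index $z$ with $e_z=1$ *medium* if $r/200<z\le r/100$, and *large* if $z>r/2$. Put $n_0=\lfloor(\log r)^{1/3}\rfloor+2$, and let $\kappa$ be a large constant.

Call the basic data *good* if $\sum e_i\le r^2$ and the following hold for every $\alpha$ with $e\le r/\kappa$ and $W\ne0$.

**(G1)** $\dim W\le n_0$.

**(G2)** There are a subspace $V_0\subset V$ of codimension at most one, disjoint sets $Z,A$ of medium indices, and a set $Q$ of large indices, such that:

* $|Z|\ge\sqrt r$ and $|A|,|Q|\le n_0+2$;
* $\omega_z=0$ for $z\in Z$, and $\nu_z|_{V_0}=0$ for $z\in Z\cup A$;
* the $\omega_a$ with $a\in A$ span $W^*$, and the $\nu_q$ with $q\in Q$ span $V_0^*$.

**Proposition 5.** $\displaystyle\lim_{\kappa\to\infty}\limsup_{r\to\infty}\Pr_{\rm model}(\text{the basic data are not good})=0$.

We first prove a counting lemma.

**Lemma 6.** *Let $H$ be a hyperplane in a finite $\mathbb F_2$-space $\mathcal V$. Let $b_0$ and $\langle\ ,\ \rangle$ be pairings $H\times\mathcal V\to\mathbb F_2$, the second of rank $\varrho$ and symmetric on $H\times H$. Put $b=b_0+S$, where $S$ is a uniformly random symmetric form on $\mathcal V$. Call a subspace $U\subset H$ invariant if $\langle U,x\rangle=0$ implies $b(U,x)=0$. The expected number of invariant subspaces of dimension $n$ is at most*
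$$16(n+1)(2^{-n}+2^{-\varrho/2}).$$

*Proof.* Let $m=\dim H$. Given $U$, put $U'=\{x:\langle U,x\rangle=0\}$ and $J_0=\{u\in U:\langle u,\mathcal V\rangle=0\}$. Write $U\cap U'=J_0\oplus J$, with summands of dimensions $j_0$ and $j$. Invariance prescribes $S$ on the subspace $U\cdot U'\subset\operatorname{Sym}^2\mathcal V$, whose dimension is
$$n(m+1-n+j_0)-\binom{j_0+j}2\ \ge\ n(m+1-n)-\binom j2.\tag{3}$$

First count the $U$ for which $J$ meets the radical of $\langle\ ,\ \rangle|_{H\times H}$ trivially. Choosing a basis one vector at a time shows that there are at most $4\cdot2^{jm-\binom j2-j^2}$ such isotropic $J$. For each there are at most $4\cdot2^{(n-j)(m-j-n)}$ subspaces $U$ with $J\subset U\subset J^\perp$. The product is $16\cdot2^{n(m-n)-\binom j2}$. By (3), these $U$ contribute at most $16\cdot2^{-n}$.

Otherwise $J$ contains a unique vector $u$ such that $\langle u,\cdot\rangle$ is the nonzero form vanishing on $H$. There are at most $2^{m-\varrho}$ such vectors in $H$. The previous count, applied in $H/\langle u\rangle$, gives at most $16\cdot2^{(n-1)(m-n)-\binom{j-1}2}$ subspaces $U$ for each $u$. By (3), these contribute at most $16\cdot2^{j-1-\varrho}$. Isotropy gives $j-1\le\varrho/2$. Summing over $j$ proves the lemma. ∎

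*Proof of Proposition 5.* The bound $\sum e_i\le r^2$ holds with probability $1-o(1)$. With probability $1-o(1)$, each value of $\varepsilon_z$ also occurs for at least $r/1000$ medium and $r/1000$ large indices, and some index with $e_i=1$ is neither medium nor large.

For a power of two $e\le r/\kappa$, put $m=|P|$. By Chebyshev's inequality, outside total probability $O(1/\kappa)$ the following holds for all such $e$: we have $m\ge r/(2e)$, and each value of $\varepsilon_i$ occurs at least $m/5$ times in each of $P_0$ and $P_1$.

Condition on $e_i,\varepsilon_i$ with these properties, and fix $e$. We show that (G1) and (G2) hold for all $t$, outside probability $O(2^{-(\log m)^{1/3}/2})$. The sum of these bounds over $e$ tends to $0$ as $\kappa\to\infty$.

Restrict $B,D,E,\varepsilon,\delta$ to the coordinates in $P$. Put $o=\mathbf 1$ if $e=1$ and $o=0$ otherwise, so that $\delta=Do$. By (2), $B=B_0+S$, where $B_0$ is fixed and $S$ is uniform among symmetric matrices with $So=0$. When $e>1$, the diagonal is randomized by the symbols involving an index outside $P$.

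*Step 1: a dimension bound.* Let $U_0$ be the largest subspace of $H=\varepsilon^\perp\cap\delta^\perp\subset\mathbb F_2^P$ with $BU_0\subset DU_0$. Apply Lemma 6 to the pairings $x\cdot Bu$ and $x\cdot Du$, on the following spaces.

* If $e>1$, use $H\subset\mathbb F_2^P$.
* If $e=1$ and $o\notin H$, use $H\subset\mathbb F_2^P/\langle o\rangle$.
* If $e=1$ and $o\in H$, use $H/\langle o\rangle\subset\delta^\perp/\langle o\rangle$.

The pairings are well defined by (2), the image of $U_0$ is invariant, and $\varrho\ge|P_1|-4$. So outside the allowed probability,
$$\dim U_0\le n_1:=(\log m)^{1/3}+1.$$

*Step 2: small closed subspaces are generic.* Call a subspace $Y\subset\mathbb F_2^P$ *closed* if $o\in Y$ and $BY\subset DY+EY+\langle\varepsilon\rangle$.

Consider the index sets $P_1$ and $\{i\in P_0:\varepsilon_i=1\}$. If $e=1$, consider also the set of medium indices and the set of large indices. Call $Y$ *generic* if, in each of these sets, every linear form on $Y$ equals the $i$-th coordinate for at least $\sqrt m$ indices $i$. When $e=1$, we require this only of forms taking the value $1$ at $o$.

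Let $n\le(\log m)^{3/4}$, and let $u_1,\dots,u_n$ be independent modulo $o$. The tuple $(Su_i)$ is uniform on a space of dimension at least $n(m-1)-n^2$. If $Y=\langle o,u_1,\dots,u_n\rangle$ is closed, each $Bu_i$ lies in a given space of dimension at most $2n+3$. So $Y$ is closed with probability at most $2^{-nm+7n^2}$.

By Chernoff's bound, at most $2^{nm}\exp(-\sqrt m)$ tuples give a non-generic $Y$. We may therefore assume that every closed subspace of dimension at most $(\log m)^{3/4}$ is generic.

*Step 3: the two kernels.* The *hull* of a subspace of $\overline{\mathbb F}_2^P$ is the smallest $\mathbb F_2$-subspace whose scalar extension contains it. It is spanned by the images of the subspace under the $\mathbb F_2$-linear maps $\overline{\mathbb F}_2\to\mathbb F_2$, applied coordinatewise.

View $W$ inside $\overline{\mathbb F}_2^P$. In the split case we do this by setting $w_1=0$ and omitting $w_\gamma$, which is determined by $Bw=w_\gamma\delta$. Let $U_W$ be the hull of $W$, and let $U_V$ be the hull of the projection of $V$ to the coordinates in $P$. Then
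$$U_W\subset H,\qquad BU_W\subset DU_W+\langle\delta\rangle,\qquad B^{\mathsf T}U_V\subset DU_V+\langle\varepsilon,\delta\rangle.\tag{4}$$
In the split case, the equation for $V$ from the missing column follows from the others, because $B\mathbf 1=0$ and $\mathbf 1\in H$. Outside the split case, $U_W\subset U_0$.

The space $U_0+\langle o\rangle$ is closed, hence generic, so $D$ is injective on it. Thus $D^{-1}B$ is an endomorphism of $U_0$. Outside the split case, $W$ is its $t$-eigenspace. In the split case $t=0$, and the equation $w_\gamma=0$ cuts out a subspace of $U_0\otimes\overline{\mathbb F}_2$.

Consequently $W\ne0$ for at most $n_1+1$ values of $t$, each of degree at most $n_1$, and $\dim W\le n_1+1$. This proves (G1).

Fix such a $t$, and put $Y=U_W+U_V+\langle o\rangle$. Both $W$ and the projection of $V$ are defined over $\mathbb F_2(t)$, so $\dim Y=O(n_1^2)$. By (2) and (4), $Y$ is closed. Hence it is generic. We claim that
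$$U_W\cap(U_V+\langle o\rangle)=0.\tag{5}$$
If $u$ is in the intersection, then (2) and (4) give $Eu\in\operatorname{im}D+\langle\varepsilon\rangle$. So $u$ is constant on $\{i\in P_0:\varepsilon_i=1\}$, and genericity gives $u\in\langle o\rangle$.

It remains to exclude $\mathbf 1\in U_W$ when $e=1$. This would force $\mathbf 1\in H$, so $d\equiv1\pmod8$ and $B\mathbf 1=0$. If $t\ne0$, then $D^{-1}B$ is invertible on $U_W$, a contradiction. If $t=0$, we are in the split case and the first coordinate vanishes on $U_W$, again a contradiction. This proves (5).

*Step 4: choice of indices.* Suppose $e=1$. An element of $V$ is determined by its coordinates in $P$, because $\varepsilon$ and $\delta$ are independent. Choose a linear form $\lambda$ on $U_V+\langle o\rangle$ with $\lambda(o)=1$, and let $V_0$ be the subspace of $V$ killed by its scalar extension.

By (5) and genericity, there are at least $\sqrt r$ medium coordinates that restrict to $\lambda$ on $U_V+\langle o\rangle$ and to any prescribed form on $U_W$. The zero form gives $Z$, and the other forms supply $A$. The large coordinates span $Y^*$, so they supply $Q$. Taking $A$ and $Q$ minimal gives (G2).

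Suppose $e>1$. Conditional on the $P\times P$ block of $B$, the vectors $\beta_z=(B_{zj})_{j\in P}$ for medium and large $z$ are independent and uniform. Here we use the further index with $e_i=1$ to randomize the diagonal. So, outside probability $\exp(-\sqrt r)$, every pair $(\beta_z|_Y,\varepsilon_z)$ occurs for at least $\sqrt r$ medium and $\sqrt r$ large indices, for each relevant $t$.

Let $V_0=\{v\in V:v_\varphi=0\}$. Its elements are determined by $(v_P,v_\infty)$. On $W$ and $V_0$ we have, up to nonzero scalars,
$$\omega_z(w)=\beta_z\cdot w,\qquad\nu_z(v)=\beta_z\cdot v_P+\varepsilon_z(\varepsilon\cdot v_P+v_\infty).$$
By (5), we can choose $Z$ and $A$ among the medium indices with $\varepsilon_z=0$ and $\beta_z|_{U_V}=0$. The forms $\nu_q$ for large $q$ span $V_0^*$. This gives (G2). ∎

## 5. Random bits in the higher digits

For $J\subset\{1,\dots,r\}$ and $\varsigma\in\{0,1\}$, define $\partial_j^J$ like $\partial_j$, but for the character $\psi\chi_{-1}^\varsigma\prod_{z\in J}\chi_{\ell_z^*}$. Put
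$$\partial_{j,J}=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\partial_j^{J'}.$$
Then $\partial_j=\sum_J\partial_{j,J}$ when $\varsigma=\varepsilon\cdot\mathbf 1$.

The $\partial_j^{J'}$ with $J'\subset J$ are specializations of one cocycle with values in the group ring $\Lambda[\mathbb F_2^J]$. The alternating sum of these specializations sends a group element $(h_z)\in\mathbb F_2^J$ to $(-2)^{|J|}$ if all $h_z=1$, and to $0$ otherwise. In particular,
$$\partial_{j,J}(\mathfrak F)\subset2^{|J|}\Lambda.\tag{6}$$

Call $\partial_{j,J}(y_i)$, $\partial_{j,J}(x_\infty)$ and $\partial_{j,J}(\varphi)$ *terms* of *order* $|J|$. The *support* of a term is $J$ together with those of its row and column indices that lie in $\{1,\dots,r\}$. For fixed $\varsigma$, a term depends only on the primes indexed by its support.

For $|Z|=k$, define the bit
$$\xi(Z,a;y)=2^{-k}\partial_{a,Z}(y)\bmod(2,T).$$
It is the coefficient of $(1,\dots,1)$ in the value at $y$ of the $\mathbb F_2[\mathbb F_2^Z]$-valued cocycle. It does not depend on $\varsigma$.

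**Lemma 7.** *For each regular box with $r$ large, the choices in §2 can be made so that the following holds. Let $Z\sqcup\{a\}\subset(r/200,r/100]$ with $1\le|Z|\le\sqrt r$, let $q>r/2$, and put $I=Z\cup\{a,q\}$. For $i\in I$, let $f_i$ be a function on the box with $|f_i|\le1$ that does not depend on $\ell_i$. Then*
$$\Big|\mathbb E\Big[(-1)^{\xi(Z,a;y_q)}\prod_{i\in I}f_i\Big]\Big|\le\exp(-\exp(r/500)).$$

*Proof.* Let $k=|Z|$. Fix the primes outside $I$ and apply Cauchy–Schwarz once in each remaining variable, as in the usual box-norm inequality. The $2^{k+2}$-th power of the left side is at most
$$\mathbb E_{(\ell_i,\ell_i')_{i\in Z\cup\{a\}}}\Big(\mathbb E_{\ell_q}(-1)^{\Theta(y_q)}\Big)^2.\tag{7}$$
Here $\ell_i,\ell_i'$ are independent elements of $L_i$, and $\Theta$ is the sum of $\xi$ over the $2^{k+1}$ ways of selecting one prime from each pair.

We make the choices of §2 at random. First conjugate each pair $(x_\ell,y_\ell)$ by an independent Haar-random element of $G$. Then choose the lifts of the $y_\ell$ independently and uniformly in the fibres of $\mathfrak F\to G$. We bound the expectation of (7).

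The tuples with some $\ell_i=\ell_i'$ have proportion at most $\exp(-\frac13\exp(r/400))$. Fix any other tuple, and condition on the conjugations at its primes.

Let $H=\mathbb F_2^{2k}$ be the quotient of $G$ given by the characters $\chi_{\ell^*}$ for $\ell\in\{\ell_z,\ell'_z:z\in Z\}$. Let $\partial:\mathfrak F\to\mathbb F_2[H]$ be the cocycle equal to $1$ on $x_{\ell_a}$ and $x_{\ell_a'}$, and $0$ on the other generators. It defines a surjection $\mathfrak F\to\mathbb F_2[H]\rtimes H$. We have $\Theta=\lambda\circ\partial$, where $\lambda$ is the nonzero linear form on $\mathbb F_2[H]$ given on group elements by
$$\lambda(h)=\prod_{z\in Z}(h_{\ell_z}+h_{\ell_z'}).$$

The image of $\ker(\mathfrak F\to G)$ is an ideal $\mathfrak a\subset\mathbb F_2[H]$. Put $\mathcal N=\mathbb F_2[H]/\mathfrak a$. We obtain a surjection $G\to\mathcal N\rtimes H$, unramified outside $2$, $\infty$ and the primes of the tuple. Neither $\mathfrak a$ nor this surjection depends on the choices at other primes. Indeed, the generators $x_\ell$ at other primes are killed, and their normal closure in $G$ is independent of the choices.

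If $\lambda(\mathfrak a)\neq0$, the random lifts make the signs $(-1)^{\Theta(y_\ell)}$, for $\ell\in L_q$, independent and of mean zero.

Suppose $\lambda(\mathfrak a)=0$. The signs are again independent. The mean of the sign at $\ell$ is the average of the function $(n,h)\mapsto(-1)^{\lambda(n)}$ over the Frobenius class of $\ell$ in $\mathcal N\rtimes H$. This class function is a combination, with coefficients bounded by $1$, of the irreducible characters lying over the nontrivial character $(-1)^\lambda$ of $\mathcal N$. There are at most $4^k$ of these. Each is induced from a nontrivial quadratic character of $\mathcal N\rtimes H_\lambda$, where $H_\lambda$ is the stabilizer of $\lambda$.

The corresponding fields $K'$ have degree $n\le2\cdot4^k$, and
$$\log|d_{K'}|\le n\sum_{\ell\text{ ramified}}(\log\ell+\log n)\le Y:=\exp(r/45).$$
Since $\log\ell_q\ge\exp(r/4)\ge Y^{10}$, Lemma 2 applies. Primes of $\mathcal E$ and prime ideals of degree greater than one contribute negligibly. So the average of the means over $L_q$ is at most $\exp(O(r)-Y)$ in absolute value.

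In both cases the average of the signs has variance at most $1/|L_q|$. Hence (7) has expectation at most $\exp(-\exp(r/450))$. Sum over the at most $r^22^r$ triples $(Z,a,q)$, and fix choices for which the sum is at most its expectation. Taking $2^{k+2}$-th roots proves the lemma, since $k\le\sqrt r$. ∎

Fix these choices, and put $k^*=\lfloor\sqrt r\rfloor$. **For the rest of this section and in §6 we truncate $M$.** That is, we replace each term, and each $\rho(y_i)-1$, by its representative modulo $(2^{k^*},T^{r^2})$ of degree less than $r^2$ with coefficients in $[0,2^{k^*})$. By (6), terms of order at least $k^*$ become zero.

For $1\le k<k^*$, let $\mathcal C_k$ record the basic data, the $\psi(y_i)$ modulo $(2^{k^*},T^{r^2})$, and all truncated terms of order less than $k$, for both values of $\varsigma$.

Let $Z,A$ be disjoint sets of indices in $(r/200,r/100]$ with $|Z|=k$. Let $Q$ be a set of indices exceeding $r/2$, and suppose $|A||Q|+1\le\log r$. For $a\in A$ and $q\in Q$, put
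$$I_{aq}=Z\cup\{a,q\},\qquad\xi_{aq}=\xi(Z,a;y_q).$$
Let $\mathcal D$ record $\mathcal C_k$ and, for both values of $\varsigma$, all truncated terms whose support contains none of the sets $I_{aq}$.

A *star* is a family $d_0,(d_{aq})_{a\in A,q\in Q}$ in the box, all with the same value of $\mathcal D$, such that the vector $\xi(d_{aq})$ differs from $\xi(d_0)$ exactly in coordinate $(a,q)$.

**Corollary 8.** *If $\mathcal A$ is a fibre of $\mathcal C_k$ and $\mathcal A'\subset\mathcal A$ contains no star, then*
$$\Pr(\mathcal A')\le\Big(1-\frac1{\log r}\Big)\Pr(\mathcal A)+\exp(-\exp(r/600)).$$

*Proof.* Fix $(a,q)$. Each item recorded in $\mathcal D$, and each bit $\xi_{a'q'}$ other than $\xi_{aq}$, does not depend on some $\ell_i$ with $i\in I_{aq}$. So Lemma 7 bounds the correlation of any nontrivial character of $\xi$ with the indicator of any value of $\mathcal D$.

The number of values of $\mathcal D$ is at most $\exp(\exp(O(\sqrt r\log r)))$. Hence, up to the stated error in total variation, $\xi$ is uniform and independent of $\mathcal D$.

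In a fibre of $\mathcal D$, consider the vectors of $\mathbb F_2^{A\times Q}$ not attained by $\xi$ on $\mathcal A'$. As there is no star, every vector is within Hamming distance one of such a vector. So they form a proportion at least $1/(|A||Q|+1)$. ∎

## 6. Zeros away from the boundary

**Proposition 9.** *The probability that $d$ has good basic data and a zero with $\operatorname{val}\alpha\ge2\kappa/r$ is $o(1)$.*

### Discs on which a polynomial vector is small

All discs are closed discs in $\overline{\mathbb Q}_2$. For a vector of polynomials $f=\sum a_n(T-\alpha)^n$ and a disc $\Delta=\{\operatorname{val}(T-\alpha)\ge x\}$, put
$$\operatorname{val}_\Delta f=\min_n(\operatorname{val}a_n+nx).$$
This is the least valuation of $f$ on $\Delta$. Let $\deg_\Delta f$ be the largest $n$ attaining the minimum. It is the number of zeros in $\Delta$ of a generic linear combination of the entries of $f$. In particular, the degrees of disjoint subdiscs of $\Delta$ sum to at most $\deg_\Delta f$.

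Fix a disc $\mathbb D$ and $h>\operatorname{val}_{\mathbb D}f$. A *disc of level $h$* is a maximal subdisc of $\mathbb D$ on which $\operatorname{val}f\ge h$. These discs are disjoint and cover the points where $\operatorname{val}f\ge h$. Each has $\operatorname{val}_\Delta f=h$ and positive degree. They and their degrees are unchanged if we add to $f$ a vector with $\operatorname{val}_{\mathbb D}>h$.

Given $g\ge2$, call a disc of level $h$ and degree $n$ *stable* if it contains a disc of level $h+2g$ and degree greater than $9n/10$.

**Lemma 10.** *Put $k=h+g$. Let $f_0,f_1,f_2$ satisfy $\operatorname{val}_{\mathbb D}(f_i-f_j)\ge k$, and let $\Delta$ be a disc of level $h$ that is stable for all three. If $\alpha$ lies in the subdisc witnessing stability for $f_0$, then*
$$\operatorname{val}\big((f_1-f_0)\wedge(f_2-f_0)\big)(\alpha)\ge2k+g/4-2.$$

*Proof.* Let $n=\deg_\Delta f_i$. Let $\Delta_i$ be the witnessing disc for $f_i$, with centre $\alpha_i$. The discs of level $k-1$ and their degrees are the same for all three vectors. Only one of them inside $\Delta$ can have degree greater than $n/2$. Call it $\Delta'$; it contains all the $\Delta_i$.

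Let $2^y$ be the ratio of the radii of $\Delta'$ and $\Delta_i$. Their levels differ by $g+1$, so $\frac9{10}ny\le g+1$. Write
$$f_i=(T-\alpha_i)^{\lceil2n/3\rceil}G_i+R_i,\qquad\deg R_i<2n/3.$$
Since $\operatorname{val}_{\Delta_i}R_i\ge k+g$, we get
$$\operatorname{val}_{\Delta'}R_i\ge k+g-\tfrac{20}{27}(g+1)\ge k+g/4-1.$$

Put $\Pi=((T-\alpha_i)(T-\alpha_j))^{\lceil2n/3\rceil}$. The last bound shows that $f_i\wedge f_j$ differs from a multiple of $\Pi$ by a vector with $\operatorname{val}_{\Delta'}\ge2k+g/4-2$.

Write $f_i\wedge f_j=\Pi G+R$ by Euclidean division. On a disc containing the roots of $\Pi$, both summands in such a division have valuation at least that of the dividend. Applied on $\Delta'$ to the error vector just found, this gives $\operatorname{val}_{\Delta'}R\ge2k+g/4-2$. Applied on $\Delta$, it gives
$$\operatorname{val}_\Delta(\Pi G)\ge\operatorname{val}_\Delta\big(f_i\wedge(f_j-f_i)\big)\ge h+k.$$

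Let $2^x$ be the ratio of the radii of $\Delta$ and $\Delta'$. Then $nx\ge g-1$, so
$$\operatorname{val}_{\Delta'}(\Pi G)\ge h+k+\tfrac43nx\ge2k+g/3-4/3.$$
Thus $\operatorname{val}_{\Delta'}(f_i\wedge f_j)\ge2k+g/4-2$ for all $i,j$. Expanding $(f_1-f_0)\wedge(f_2-f_0)$ proves the lemma. ∎

### Proof of Proposition 9

For good data, the valuation of a zero has denominator at most $r^2$, by Lemma 1. So the zeros in question lie in one of $O(r^4)$ regions $\Sigma$. These are the circles $\operatorname{val}\alpha=s$, for $s\in[2\kappa/r,1]$ of denominator at most $r^2$, and the disc $\operatorname{val}\alpha\ge1+r^{-2}$.

Fix $\Sigma$, and let $\mathbb D$ be the smallest disc containing it. Let $M$ be the truncated matrix, normalized for $\Sigma$. Its entries are integral on $\mathbb D$, so its reduction is constant on every smaller disc. A smaller disc that meets $\Sigma$ lies in $\Sigma$. The datum $\mathcal C_k$ determines $M$ up to a matrix with $\operatorname{val}_{\mathbb D}\ge k$.

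Write $\wedge^mM$ for the vector of $m\times m$ minors. These have degree less than $r^3$. On $\Sigma$, truncation changes $M$ only by valuation at least $k^*-1$. So at a zero $\alpha\in\Sigma$,
$$\operatorname{val}\wedge^rM(\alpha)\ge k^*-1.\tag{8}$$

Put $b_{r-n_0}=1$ and $b_m=\lceil\log r\rceil^5b_{m-1}$ for $r-n_0<m\le r$. Let $\mathcal G_m$ be the event that the data are good and $\operatorname{val}\wedge^mM(\alpha)\le b_m$ for all $\alpha\in\Sigma$. By (G1), good data imply $\mathcal G_{r-n_0}$. Since $b_r=r^{o(1)}$, the event $\mathcal G_r$ excludes (8). It therefore suffices to prove
$$\Pr(\mathcal G_{m-1}\setminus\mathcal G_m)\le\exp(-(\log r)^2).\tag{9}$$

Put $f=\wedge^mM$, $b=b_{m-1}$ and $g=8b+32$. Below, $h$ is an integer with $b<h\le b_m$, and $k=h+g<k^*$. The event $\mathcal G_{m-1}$ is determined by $\mathcal C_k$.

**Claim.** *Fix a fibre of $\mathcal C_k$ inside $\mathcal G_{m-1}$, and a point $\alpha\in\Sigma$ with $W\neq0$. Take $Z,A,Q$ from (G2), and shrink $Z$ to size $k$. Suppose a star in this fibre has centre $d_0$, whose vector $f_0$ satisfies $\operatorname{val}f_0(\alpha)\ge k$. Then two other members of the star have vectors $f_1,f_2$ with*
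$$\operatorname{val}\big((f_1-f_0)\wedge(f_2-f_0)\big)(\alpha)\le2k+2b+4.\tag{10}$$

*Proof of the claim.* Evaluate all matrices at $\alpha$. Choose bases over $\mathcal O$ in which the matrix $M_0$ of $d_0$ is diagonal, with entries $\pi_1\mid\pi_2\mid\cdots$. Then
$$\operatorname{val}(\pi_1\cdots\pi_{m-1})\le b,\qquad\operatorname{val}\pi_m\ge k-b>b+2.$$

Let $w$ be the $m$-th basis vector of the source. Its reduction $\bar w$ is a nonzero element of $W$. The coordinate forms $m,\dots,r+2$ on the target reduce to a subspace of $V$ of dimension at least three. So their $\mathcal O$-span contains $v,v'$ whose reductions are independent elements of $V_0$.

Now use the original coordinates. For $j$ with $e_j=1$, we have $w_j\in\eta\mathcal O$, and $w_j/\eta$ reduces to $\omega_j(\bar w)$ up to a nonzero scalar. If $e=1$, this is the definition of $\omega_j$. If $e>1$, it follows from row $j$ of the congruence $M_0w\equiv0\pmod{\pi_m}$, namely
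$$\eta\Big(t_jw_j+\sum_i\partial_i(y_j)w_i\Big)\equiv0\pmod{\pi_m},$$
because $\eta t_j$ is a unit and $\bar w$ is supported on $P$.

Let $M_{aq}$ be the matrix of $d_{aq}$. Only terms whose support contains some $I=I_{a'q'}$ contribute to $v(M_{aq}-M_0)w$. Consider such a term, in row $i$ and column $j$. Since $|I|=k+2$, its order is at least $k$.

* If the order is at least $k+2$, its contribution has valuation at least $k+2>k+2\operatorname{val}\eta$.
* If the order is $k+1$, then $i$ or $j$ lies in $I$. The contribution has valuation at least $k+1+\operatorname{val}\eta>k+2\operatorname{val}\eta$.
* If the order is $k$, then $i$ and $j$ are distinct elements of $I$, and $J=I\setminus\{i,j\}$. The contribution is divisible by $2^k\eta^2$, and the quotient reduces to a multiple of $\nu_i(\bar v)\omega_j(\bar w)$. By (G2), this vanishes unless $(i,j)=(q',a')$.

In the last case, the leading coefficient of the term is $\xi_{a'q'}$. It changes exactly when $(a',q')=(a,q)$. Therefore
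$$\frac{v(M_{aq}-M_0)w}{2^k\eta^2}\equiv c_a\,\nu_q(\bar v)\,\omega_a(\bar w)\pmod{\mathfrak m}\tag{11}$$
with $c_a\ne0$. The same formula holds for $v'$.

Choose $a\in A$ with $\omega_a(\bar w)\ne0$. Choose $q,q'\in Q$ such that $\nu_q,\nu_{q'}$ are independent on $\langle\bar v,\bar v'\rangle$.

In the diagonalizing bases, form the minor with columns $1,\dots,m$ and rows $1,\dots,m-1,v$. It is an $\mathcal O$-linear form in $f$. On passing from $M_0$ to $M_{aq}$, it changes by
$$\pi_1\cdots\pi_{m-1}\,v(M_{aq}-M_0)w\pmod{(2^k\pi_m,\,2^{2k})}.$$
The modulus has valuation greater than $k+b+2$. By (11), the $2\times2$ matrix of these changes, for $v,v'$ and $d_{aq},d_{aq'}$, has determinant of valuation at most $2(k+b+2)$. This proves the claim. ∎

We apply the claim twice. There are at most $\exp(\exp(O(\sqrt r\log r)))$ fibres of $\mathcal C_k$, so in each step below the errors from Corollary 8 total at most $\exp(-r)$.

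*One point.* Fix $\alpha^*\in\Sigma$, and let $u_h$ be the probability that $\mathcal G_{m-1}$ holds and $\operatorname{val}f(\alpha^*)\ge h$. This event is a union of fibres of $\mathcal C_k$. In such a fibre, the subset where $\operatorname{val}f(\alpha^*)\ge h+2g$ contains no star. Indeed, for a star in that subset the left side of (10) would be at least $2k+2g$. So
$$u_{h+2g}\le(1-1/\log r)\,u_h+\exp(-r).$$
Put $h_0=b+1+2g\lceil\log r\rceil^4$. Then $u_{h_0}\ll\exp(-(\log r)^3)$. Let $\mathcal G'$ be the event that $\mathcal G_{m-1}$ holds and $\operatorname{val}f(\alpha^*)<h_0$.

*All points.* On $\mathcal G'$, for $h\ge h_0$, define
$$\Phi_h=\sum_\Delta(\deg_\Delta f)^2\le r^6,$$
where $\Delta$ runs over the discs of level $h$ that meet $\Sigma$. Put $\Phi_h=0$ outside $\mathcal G'$. The event $\mathcal G'$, these discs, and their degrees are determined by $\mathcal C_k$.

Fix a fibre of $\mathcal C_k$ in $\mathcal G'$, and one such disc $\Delta$. The reduced matrix is constant on $\Delta$, so one choice of $Z,A,Q$ serves for all its points. The set of $d$ in the fibre for which $\Delta$ is stable contains no star. Otherwise Lemma 10 would contradict (10), since $g/4-2=2b+6$.

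If $\Delta$ has degree $n$, its subdiscs of level $h+2g$ contribute at most $n^2$ to $\Phi_{h+2g}$. If $\Delta$ is not stable, they contribute at most $\frac9{10}n^2$. Corollary 8 therefore gives
$$\mathbb E\,\Phi_{h+2g}\le\Big(1-\frac1{10\log r}\Big)\mathbb E\,\Phi_h+\exp(-r).$$

After $\lceil\log r\rceil^4$ steps we reach a level $h\le b_m$ with $\mathbb E\,\Phi_h\ll r^6\exp(-\frac1{10}(\log r)^3)$. If $\mathcal G'$ holds and $\Phi_h=0$, then $\mathcal G_m$ holds. Since $\Phi_h$ is a nonnegative integer, this proves (9) and Proposition 9. ∎

## 7. Zeros near the boundary

**Proposition 11.** *For fixed $\kappa$, the probability that $d$ has a zero with $\operatorname{val}\alpha<2\kappa/r$ is at most $4p_0+o(1)$.*

*Proof.* Let $e^*$ be the power of $2$ in $(r/(8\kappa),r/(4\kappa)]$. Call $i$ *special* if $e_i\ge e^*$.

By Lemma 4, some $i<\sqrt r$ is special with probability at most $p_0+o(1)$. By Lemma 2, the other indices are special independently, each with probability $(1+o(1))/e^*$. There are at most $r^{7/4}$ close pairs. So there is a constant $m_0$ such that, outside probability $2p_0+o(1)$, there are at most $m_0$ special indices, all are at least $\sqrt r$, and no two are close. Condition on such a set of special indices, and relabel it $1,\dots,m$ in increasing order.

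*Step 1: symbols in a fixed layer.* Let $N$ be a fixed power of $2$, to be chosen later, and let $K\subset\mathbb Q_\infty$ have degree $N$. Put $\Omega=\mathbb F_2[[T]]$. Then $\psi$ identifies $\mathbb F_2[\operatorname{Gal}(K/\mathbb Q)]$ with $\Omega/T^N$.

By Weber's theorem, the narrow class number $h^+$ of $K$ is odd. In particular $K$ has a unit $u$ that is negative at exactly one real place. For every prime $\mathfrak l$ of $K$, fix a totally positive generator of $\mathfrak l^{h^+}$.

For large $r$ the special primes split completely in $K$. Choose a prime $\mathfrak l_i$ above each of them uniformly at random, and let $\lambda_i$ be the corresponding generator. Write $[x/\mathfrak l]\in\mathbb F_2$ for the additive quadratic residue symbol. Define elements of $\Omega/T^N$ by
$$b_j=\sum_g[u/g\mathfrak l_j]\,\psi(g),\qquad R_{ij}=\sum_g[\lambda_i/g\mathfrak l_j]\,\psi(g).$$
Here $g$ runs over $\operatorname{Gal}(K/\mathbb Q)$, and $g=1$ is omitted in $R_{ii}$.

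The *individual data* of $\mathfrak l_i$ are $b_i$, $R_{ii}$, and the square class of $\lambda_i$ in $K\otimes\mathbb Q_2$. They take boundedly many values. Let $\iota$ be the involution of $\Omega$ that inverts $1+T$. Quadratic reciprocity gives
$$R_{ji}=\iota R_{ij}+h_{ij}\qquad(i<j),\tag{12}$$
where $h_{ij}$ depends only on the individual data.

Each $b_j$ is asymptotically uniform. Indeed, a nontrivial additive character of $b_j$ is the residue symbol of a unit that is not totally positive. This character remains nontrivial after multiplication by the characters of $\operatorname{Gal}(\mathbb Q_\infty/K)$ that detect the condition $e_j\ge e^*$. Lemma 2 applies with $Y=r^2$.

The $R_{ij}$ with $i<j$ are asymptotically jointly uniform and independent of the individual data. To see this, take a nontrivial character of these variables, involving $R_{ij}$ say, and multiply it by the indicator of given individual data. Fix all primes except $\mathfrak l_i$ and $\mathfrak l_j$. We obtain a bilinear average, with bounded coefficients, of the symbol $(\lambda/\mathfrak l_j)$, where $\lambda$ is a nonempty product of distinct conjugates of $\lambda_i$.

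Apply Cauchy–Schwarz in $\mathfrak l_j$, and extend that sum to all ideals of norm at most $\max L_j$. Two choices of $\mathfrak l_i$ over different rational primes give a nonprincipal character, whose modulus has norm $\ell_i^{O(1)}$. By (A5), the square of the average is at most
$$\exp(O(r))\big(\ell_i^{-1}+\ell_i^{O(1)}\ell_j^{-c}\big).$$
This is $o(1)$, because $\log\log\ell_i\ge\sqrt r/2$ and the pair is not close.

*Step 2: the equations satisfied at a zero.* Let $\alpha$ be a zero with $s=\operatorname{val}\alpha<2\kappa/r$. Scale the cocycle $c$ of Lemma 1 to be integral and nonzero modulo $\mathfrak m$. For large $r$ we have $Ns\le1/2$ and $e^*\ge2N$. Then $T\mapsto\alpha$ embeds $\Omega/T^N$ in $\mathcal O/\alpha^N$.

The restriction of $c\bmod\alpha^N$ to the absolute Galois group of $K$ is a homomorphism $\theta$, satisfying $\theta(gxg^{-1})=\psi(g)\theta(x)$. It is locally trivial above $2$ and $\infty$. At a non-special prime dividing $d$, equation (1) shows that $c$ has valuation greater than $1/2$ on inertia. So $\theta$ is ramified only at special primes.

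Let $w_i$ be the value of $c$ on an inertia generator above $\mathfrak l_i$. Some $w_i$ is a unit, since $\gamma$, $\sigma$ and any choice of inertia generators generate $G$. Choose a Frobenius element $y$ in the same decomposition group with $\chi_d(y)=1$, and put $\tau_e=((1+\alpha)^e-1)/2$.

We have $\frac12(\rho_\alpha(y)-1)\in\tau_{e_i}(1+\alpha^N\mathcal O)$. So (1) shows that $\tau_{e_i}w_i$ is integral and $\theta(y)=\tau_{e_i}w_i$. Artin reciprocity, applied to $u$ and to $\lambda_i$, gives
$$\sum_jb_jw_j\equiv0,\qquad\sum_jR_{ij}w_j+\beta_iw_i\equiv\tau_{e_i}w_i\pmod{\alpha^N}$$
for some $\beta_i\in\mathbb F_2$.

For $e\ge e^*$ we have $\operatorname{val}\tau_{2e}\ge\operatorname{val}\tau_e+2Ns$. So at most one such $e$ has $|\operatorname{val}\tau_e|<Ns$. Let $S_1$ be the set of $i$ for which $e_i$ is this value, and let $S_0$ be the set of $i$ with $\operatorname{val}\tau_{e_i}\ge Ns$. Outside $S=S_0\sqcup S_1$ we have $w_i\equiv0$.

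Put $R'=R+\operatorname{diag}(\beta_i)$. The vector $(w_j)_{j\in S}$ has a unit entry and solves, in $\mathcal O/\alpha^N$, the homogeneous system
$$b\cdot w=0,\qquad(R'w)_i=0\ \ (i\in S_0),\qquad(R'w)_iw_j=(R'w)_jw_i\ \ (i,j\in S_1).\tag{13}$$

*Step 3: elimination.* There are at most $6^{m_0}$ choices of $S_0,S_1,\beta$. Fix one. Treat the entries of $b$ and $R'$ as variables, and let $\mathfrak I\subset\mathbb F_2[b,R']$ be the projective elimination ideal of (13). Over an algebraically closed field, its zeros are the $(b,R')$ for which (13) has a nonzero solution. Over any $\mathbb F_2$-algebra, a solution with a unit entry forces $\mathfrak I$ to vanish. So Step 2 shows that $\mathfrak I$ vanishes at our $(b,R')$ in $\Omega/T^N$.

Work over an algebraically closed field. Fix the diagonal of $R'$, and fix $b$ with all $b_j\ne0$. We claim that (13) has no nonzero solution for generic off-diagonal entries. A nonzero $w$ with $b\cdot w=0$ has at least two nonzero entries, so $R'w$ is a surjective affine function of the off-diagonal entries.

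* The $w$ with $w|_{S_1}\ne0$ form a projective family of dimension at most $|S|-2$, and each imposes $|S|-1$ conditions.
* The $w$ with $w|_{S_1}=0$ form a projective family of dimension at most $|S_0|-2$, and each imposes $|S_0|$ conditions.

The claim follows by counting dimensions.

Choose $n$ with $m_02^{-n}\le p_0$. Consider the compact set of parameters $(b_j,R'_{ii},h_{ij})$ with entries in $\Omega$ and all $b_j\notin T^n\Omega$. For given parameters, choose $R'_{ij}\in\Omega$ for $i<j$ independently by Haar measure, and define $R'_{ji}$ by (12). Let $f_N$ be the probability that $\mathfrak I$ vanishes modulo $T^N$.

The ring $\Omega$ is free of rank two over the infinite compact ring $\Omega^\iota$. The pair $(x,\iota x)$ is obtained from the two coordinates of $x$ by a linear change that is invertible over the fraction field. Hence a nonzero polynomial in the $R'_{ij}$ and $\iota R'_{ij}$ vanishes with probability zero.

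By the claim, $f_N$ decreases to $0$ at every parameter value. Each $f_N$ is locally constant, so the convergence is uniform by Dini's theorem. Choose $N\ge n$ such that $f_N\le p_06^{-m_0}$ for all parameters, all $m\le m_0$, and all $S_0,S_1$.

By Step 1, some $b_j$ is divisible by $T^n$ with probability at most $p_0+o(1)$. Outside that event, one of the systems (13) has a solution with a unit entry with probability at most $p_0+o(1)$. Adding the $2p_0+o(1)$ discarded at the start proves the proposition. ∎

## 8. Proof of the Theorem

Fix $p_0>0$, and take $C,k_0,C_1$ from Lemmas 3 and 4. By Proposition 5 and Lemma 4, we can choose $\kappa$ so that, in every regular box, the basic data fail to be good with probability at most $2p_0+o(1)$.

Every bad $d$ has a zero, by Lemma 1. Propositions 9 and 11 therefore show that the proportion of bad $d$ in a regular box is at most $6p_0+o(1)$.

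The regular boxes are disjoint subsets of $[1,2X]$, and they miss at most $p_0X$ of the odd squarefree $d\le X$. So at most $(13p_0+o(1))X$ odd squarefree $d\le X$ are bad. Each accounts for at most two fields, $\mathbb Q(\sqrt d)$ and $\mathbb Q(\sqrt{2d})$. Since $p_0$ is arbitrary, $o(X)$ real quadratic fields of discriminant at most $X$ have $\lambda_2\neq0$. As $\mu_2=0$ by [FW], the Theorem follows. ∎
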